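\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\bu}{{\mathbf u}}
\newcommand{\bv}{{\mathbf v}}
\newcommand{\bw}{{\mathbf w}}
\newcommand{\bg}{{\mathbf g}}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\bF}{{\mathbf F}}
\newcommand{\bI}{{\mathbf I}}
\newcommand{\bJ}{{\mathbf J}}
\newcommand{\bS}{{\mathbf S}}
\newcommand{\bT}{{\mathbf T}}
\newcommand{\BR}{{\mathbb R}}
\newcommand{\BT}{{\mathbb T}^2}
\newcommand{\dBT}{\dot{\mathbb T}^2}
\newcommand{\CB}{{\mathcal B}}
\newcommand{\CD}{{\mathcal D}}
\newcommand{\CK}{{\mathcal K}}
\newcommand{\CZ}{{\mathcal Z}}
\newcommand{\pd}{\partial}
\newcommand{\dv}{{\rm div}\,}
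\newcommand{\DV}{{\rm Div}\,}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\diag}{{\rm diag}}

\begin{document}
\title{Finite time blow-up of strong solutions for two dimensional
Oldroyd-B and FENE-P flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct strong solutions of the unforced Oldroyd-B and FENE-P equations on the two dimensional torus whose stress and velocity gradient become unbounded in finite time. The solutions belong to the maximal $L_p$-$L_q$ regularity class, with initial stress in $W^1_q$ for some $q>2$, and the physical parameters are arbitrary. For FENE-P the polymer density is constant and the conformation tensor is uniformly positive definite. For Oldroyd-B we treat constant polymer density with no sign condition on the stress, and also positive definite conformation tensor with a polymer density vanishing at one point. The stress is eliminated by integration along characteristic curves, partly from the blow-up time, and the velocity is found by a fixed point argument.
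\end{abstract}

\section{Introduction}

A small amount of long polymer molecules makes a viscous liquid elastic. The molecules are strongly stretched near a hyperbolic stagnation point, and the computations of Thomases and Shelley \cite{TS} show that the elastic stress concentrates there. Two standard descriptions of such liquids are the Oldroyd-B model \cite{O} and the FENE-P model \cite{BDJ}. Both couple the Navier-Stokes equations with a transport equation without diffusion. In two dimensions the Navier-Stokes equations alone are globally well-posed. Whether this survives the coupling, for large data, is a long-standing question (cf.\ \cite{CM,CK}). We show that the answer is negative for strong solutions with stress in $W^1_q$, where $q>2$ is close to $2$.

Our starting point is the treatment of compressible-incompressible two-phase flows by Shibata \cite{S}. He expresses the hyperbolic unknown, there the mass density, through the velocity by integrating along characteristic curves. What remains is a parabolic problem, to which maximal $L_p$-$L_q$ regularity and a fixed point theorem apply. We eliminate the elastic stress in the same way. Since a characteristic curve can be followed in either direction, we are free to prescribe an unbounded stress at the \emph{final} time, while the parabolic problem is still solved forward. The main task is to show that the stress so obtained is regular at all earlier times.

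\section{Modeling}

Let $\BT=(\BR/2\pi\mathbb Z)^2$. The velocity $\bu=(u_1,u_2)$, the pressure $\mathfrak p$ and the symmetric elastic stress $\bS$ satisfy
\begin{equation}\label{NS}
\pd_t\bu+\bu\cdot\nabla\bu-\nu\Delta\bu+\nabla\mathfrak p=\DV\bS,
\qquad \dv\bu=0,
\end{equation}
with viscosity $\nu>0$. We write $(\nabla\bu)_{ij}=\pd_ju_i$, and ${}^T\bF$ is the transpose of $\bF$. A molecule is regarded as two beads joined by a spring, with relaxation rate $k>0$. Let $\rho$ be the polymer density and $\bA$ the conformation tensor, that is, the second moment of the end-to-end vector.

\medskip\noindent
(1) For Hookean springs $\bS=\rho\bA$, and one obtains the \emph{Oldroyd-B model} (cf.\ \cite{CK,CS}):
\begin{equation}\label{OB}\begin{split}
\pd_t\bS+\bu\cdot\nabla\bS&=(\nabla\bu)\bS+\bS\,{}^T(\nabla\bu)-k(\bS-\rho\bI),\\
\pd_t\rho+\bu\cdot\nabla\rho&=0.
\end{split}\end{equation}
If $\rho$ is a constant $\rho_*>0$, then $\bT=\bS-\rho_*\bI$ satisfies the classical equation
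\begin{equation}\label{OBc}
\pd_t\bT+\bu\cdot\nabla\bT-(\nabla\bu)\bT-\bT\,{}^T(\nabla\bu)+k\bT
=\rho_*(\nabla\bu+{}^T(\nabla\bu)).
\end{equation}
Along a characteristic curve of $\bu$, let $\bF'=(\nabla\bu)\bF$ and $\bF(0)=\bI$. The solution of \eqref{OB} with initial value $(\bS_0,\rho_0)$ is
\begin{equation}\label{lodge}
\bS(t)=e^{-kt}\bF(t)\Bigl(\bS_0+k\rho_0\int_0^te^{k\sigma}
\bF(\sigma)^{-1}\,{}^T\bF(\sigma)^{-1}\,d\sigma\Bigr){}^T\bF(t).
\end{equation}

\noindent
(2) For springs of maximal length $\sqrt b$ and constant density $\rho_*$, the Peterlin closure gives the \emph{FENE-P model}:
\begin{equation}\label{FP}\begin{split}
&\pd_t\bA+\bu\cdot\nabla\bA=(\nabla\bu)\bA+\bA\,{}^T(\nabla\bu)-k(\psi^{-1}\bA-\bI),\\
&\bS=\rho_*\psi^{-1}\bA,\qquad \psi=1-b^{-1}\tr\bA.
\end{split}\end{equation}
Its physical states are those with $\bA$ positive definite and $\psi>0$.

\section{Problem}

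We ask whether every strong solution can be continued for all time. Function spaces are taken over $\BT$ unless another set is indicated.

\begin{definition}
Let $q>2$. A solution of \eqref{NS}, \eqref{OB} is a \emph{strong solution} on $[0,T)$ if, for all $T'<T$,
\begin{align*}
\bu&\in W^1_2((0,T'),L_q)\cap L_2((0,T'),W^2_q),\\
(\bS,\rho)&\in W^1_\infty((0,T'),L_q)\cap L_\infty((0,T'),W^1_q).
\end{align*}
For \eqref{NS}, \eqref{FP} we replace $(\bS,\rho)$ by $\bA$ and require $\inf_{\BT\times(0,T')}\psi>0$.
\end{definition}

Strong solutions are determined by their initial data. Indeed, let $E$ be the squared $L_2$ norm of the difference of two solutions, with velocities $\bu$ and $\tilde\bu$. The embeddings $W^1_q\subset L_\infty$ and $W^1_2\subset L_{2q/(q-2)}$ give, on $(0,T')$,
$$E'+2\nu\|\nabla(\bu-\tilde\bu)\|_{L_2}^2\le
C(1+\|(\nabla\bu,\nabla\tilde\bu)\|_{L_\infty})E+C\|\bu-\tilde\bu\|_{W^1_2}E^{1/2},$$
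and Gronwall's inequality applies. Our main results are as follows.

\begin{theorem}\label{main1}
Let $\nu,k,\rho_*>0$, and choose either of the following conditions.
\begin{itemize}
\item[\rm(1)] $\rho\equiv\rho_*$, so that \eqref{OB} is the classical equation \eqref{OBc}.
\item[\rm(2)] $\bS_0=\rho_0\bA_0$ with a constant positive definite matrix $\bA_0$, where $\rho_0(x)>0$ for $x\ne0$ and $\rho_0(0)=0$.
\end{itemize}
There exist $q>2$ and $C,T_0>0$ such that, for every $T\in(0,T_0)$, problem \eqref{NS}, \eqref{OB} has a strong solution on $[0,T)$ which satisfies the chosen condition, has initial data $\bu_0\in W^2_q$, $(\bS_0,\rho_0)\in W^1_q$, and obeys
$$\frac{1}{C(T-t)}\le\|\bS(t)\|_{L_\infty},\ \|\nabla\bu(t)\|_{L_\infty}
\le\frac{C}{T-t}\qquad(0\le t<T).$$
\end{theorem}

\begin{theorem}\label{main2}
Let $\nu,k,\rho_*,b>0$. There exist $q>2$ and $C,T_0>0$ such that, for every $T\in(0,T_0)$, problem \eqref{NS}, \eqref{FP} has a strong solution on $[0,T)$ with $\bu_0\in W^2_q$, $\bA_0\in W^1_q$, $\bA\ge\frac b4\bI$ and
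$$\frac{1}{C\sqrt{T-t}}\le\|\bS(t)\|_{L_\infty},\ \|\nabla\bu(t)\|_{L_\infty}
\le\frac{C}{\sqrt{T-t}}\qquad(0\le t<T).$$
Moreover, $\tr\bA(0,t)\to b$ as $t\to T$: the maximal extension is reached in finite time.
\end{theorem}

\begin{remark}
(1) Local existence for \eqref{NS}, \eqref{OBc} is due to Guillop\'e and Saut \cite{GS}. Fern\'andez-Cara, Guill\'en and Ortega \cite{FGO} proved it in bounded domains for arbitrary symmetric initial stress in $W^1_q$, with $q$ larger than the dimension. Chemin and Masmoudi \cite{CM} and Lei, Masmoudi and Zhou \cite{LMZ} gave blow-up criteria. Global regular solutions are known for small data \cite{CM,CS}, and in two dimensions when stress diffusion is added \cite{CK}. Masmoudi \cite{M} constructed global weak solutions of the FENE-P model. We know of no earlier example of blow-up for unforced finite energy strong solutions of either two dimensional model with $\nu>0$.

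(2) Our initial stresses are H\"older continuous with a small exponent. We do not settle the problem for $C^\infty$ data. Nor do we settle it for the Oldroyd-B model with uniformly positive definite $\bS_0$: in Theorem \ref{main1} (1), $\bS_0$ is not positive definite.

(3) Besides \cite{S}, we use the following ideas. The extraction of a leading hyperbolic flow from a singular integral goes back to Kiselev and \v Sver\'ak \cite{KS}. The gain of a factor $1/\alpha$ for functions of $|x|^\alpha$ is the basis of Elgindi's $C^{1,\alpha}$ blow-up for the Euler equations \cite{E}. C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ} construct Euler singularities backward from the blow-up time, with outer regions deforming inner ones. Subtracting a stationary solution from the velocity is familiar for compressible fluids \cite{SWZ}. The use of both time directions in Section \ref{sec:OB} follows the Lyapunov-Perron method.
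\end{remark}

The substitution $\bu=\nu\tilde\bu(x,\nu t)$, $(\bS,\rho)=\nu^2(\tilde\bS,\tilde\rho)(x,\nu t)$, $k=\nu\tilde k$ allows us to assume $\nu=1$ from now on.

\section{Maximal $L_p$-$L_q$ regularity}\label{sec:MR}

In this section we reduce both theorems to estimates for the stress transported by a given velocity.

We identify $\BT$ with $[-\pi,\pi]^2$, use polar coordinates $(r,\theta)$, and set $\dBT=\BT\setminus\{0\}$. Functions are regarded as depending on $\tau=T-t$, and
$$\CD=\pd_\tau-\bu\cdot\nabla=-(\pd_t+\bu\cdot\nabla).$$
A field is \emph{reflection invariant} if it is invariant under $x_1\mapsto-x_1$ and $x_2\mapsto-x_2$. Thus $u_i$ is odd in $x_i$ and even in the other variable, $S_{11}$ and $S_{22}$ are even in both variables, and $S_{12}$ is odd in both. Fix a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,2]$ and $\chi=0$ on $[3,\infty)$, and put
$$\phi(z)=\tfrac1{100}\exp\bigl(-32(1-z)^{1/4}\bigr)\quad(0\le z\le1),\qquad
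\eta=\frac{\phi(0)}{16},\qquad\delta=\frac\eta{20}.$$
With a small parameter $\alpha>0$, the two models correspond to the choices
\begin{equation}\label{par}
\begin{array}{l|cccc}
&n&B&\ell&(\kappa_1,\kappa_2)\\ \hline
\text{Oldroyd-B}&1&100&\tau&(75,125)\\
\text{FENE-P}&2&\rho_*b\delta^2/(24\alpha^2)&(4B\tau/(3\alpha))^{1/2}&(7/4,7/4)
\end{array}
\end{equation}
We define functions of $(r,\tau)$ by
$$R=r^\alpha,\quad D=(R^n+\ell^n)^{1/n},\quad\Theta=\frac DR,\quad z=\frac\ell D,\quad
h_i=\frac{\alpha B}{R}\,\Theta^{-\kappa_i}.$$

There will be two large constants $K,Y\ge2$. \emph{Throughout, $\alpha$ is sufficiently small depending on $K,Y$, and $T$ is sufficiently small depending on $K,Y,\alpha$.} Constants $C$ depend only on $k,\rho_*,b$. Constants in $O(\cdot)$ may also depend on $K,Y$, and constants $C_\alpha$ on $K,Y,\alpha$. None depends on $T$. In particular we assume $\ell\le\alpha$ and $D\le2$. Note that
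\begin{equation}\label{slow}
h_2\le h_1\le\frac{\alpha B}{D},\qquad 0\le r\pd_r\log D\le\alpha,\qquad
|r\pd_r\log h_i|\le125\alpha.
\end{equation}

Let $m=9/4$, so that $1-2/m=1/9$. Put $\Omega_s=\{s/2<r<2s\}$ for $0<s<1$, $\Omega_1=\{r>1/2\}$, and
$$[g]=\sup_{0<s\le1}\|g\|_{L_m(\Omega_s)},\qquad
\CZ\varphi=r^{1/9}\Bigl(\frac{|\pd_1\varphi|}{h_1}+\frac{|\pd_2\varphi|}{h_2}\Bigr).$$
Morrey's inequality and \eqref{slow} give
\begin{equation}\label{morrey}
\operatorname*{osc}_{\Omega_s}\varphi\le Ch_1(s,\tau)\,[\CZ\varphi].
\end{equation}

We begin with the stationary problem
\begin{equation}\label{stokes}
-\Delta\bw+\nabla\mathfrak p=\DV\bS,\qquad\dv\bw=0,\qquad\int_{\BT}\bw\,dx=0.
\end{equation}
For $0<s\le1$ we set
$$Q(s)=\frac1{4\pi}\int_0^{2\pi}\bigl\{(S_{11}-S_{22})\cos4\theta+2S_{12}\sin4\theta\bigr\}\big|_{r=s}\,d\theta.$$

\begin{lemma}\label{lem:stokes}
Fix $\tau$. Let $\bS\in W^1_{m,{\rm loc}}(\dBT)$ satisfy $|\bS|\le M\alpha B/D$ and $[\CZ\bS]\le M$. Then $[\CZ\nabla\bw]\le CM$ and
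\begin{equation}\label{key}
\Bigl|\pd_1w_1(x)-\int_{\min(r,1)}^1Q(s)\,\frac{ds}s\Bigr|\le CM\frac{\alpha B}{D}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Phi$ be a periodic solution of $\Delta^2\Phi=\delta_0-(2\pi)^{-2}$. On the square it differs from $(8\pi)^{-1}r^2\log r$ by a smooth function. The operator $\CK:\bS\mapsto\nabla\bw$ is convolution with fourth derivatives of $\Phi$. It is bounded on $L_p$ for $1<p<\infty$, and off the origin its kernel and the gradient of its kernel are bounded by $Cr^{-2}$ and $Cr^{-3}$. Taking Fourier series in \eqref{stokes}, we find
$$\pd_1w_1=-\pd_1^2\pd_2^2\Phi*(S_{11}-S_{22})+\pd_1\pd_2(\pd_1^2-\pd_2^2)\Phi*S_{12}.$$
Since $\pd_1\pd_2(r^2\log r)=\sin2\theta$, these two kernels equal, for $r>0$ and up to bounded functions,
\begin{equation}\label{ker}
\frac{\cos4\theta}{4\pi r^2}\qquad\text{and}\qquad\frac{\sin4\theta}{2\pi r^2}.
\end{equation}

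Let $E_0=\{r>1\}$ and $E_j=\{2^{-j}<r\le2^{1-j}\}$ for $j\ge1$. We have
$$\|\CK(g1_{E_j})\|_{L_m(E_l)}\le C2^{-8|j-l|/9}\|g\|_{L_m(E_j)}.$$
This follows from the $L_m$ bound if $|j-l|\le1$, and from the kernel bound and H\"older's inequality otherwise. The weight $\omega_i=r^{1/9}/h_i$ changes by a factor at most $C2^{|j-l|/2}$ between $E_j$ and $E_l$. Hence $[\omega_i\CK g]\le C[\omega_ig]$. Our hypotheses imply $\bS\in W^1_{3/2}(\BT)$, so $\pd_i\nabla\bw=\CK\pd_i\bS$. This proves the first assertion.

For \eqref{key}, let $|x|=s<1$ and $N=M\alpha B/D(s,\tau)$. By \eqref{slow}, the $L_2$ norm of $\bS1_{r<4s}$ is at most $CsN$. This part of $\bS$ therefore contributes at most $CN$ to the mean of $\pd_1w_1$ over $\Omega_s$. In the contribution of $\bS1_{r\ge4s}$ we may replace the point of evaluation by $0$, with error at most $CN\int_{|y|\ge4s}s|y|^{-3}dy\le CN$. With a further error $CN$, we replace the kernels by \eqref{ker} and the region of integration by $s<|y|<1$. This proves \eqref{key} for the mean over $\Omega_s$, and \eqref{morrey} gives it at $x$. For $r\ge1$ we use the $L_2$ bound of $\CK$ and \eqref{morrey} on $\Omega_1$.
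\end{proof}

On the torus the Helmholtz projection is bounded on $L_q$ and commutes with derivatives. The following classical theorem thus reduces to maximal regularity for the heat equation and the trace theorem (cf.\ \cite{A,W}).

\begin{theorem}\label{thm:MR}
Let $2<p<\infty$, $1<q<\infty$ and $0<T\le1$. For $\bg\in L_p((0,T),W^1_q)$, the problem
\begin{equation}\label{evol}
\pd_t\bv-\Delta\bv+\nabla\mathfrak p=\bg,\qquad\dv\bv=0,\qquad\bv|_{t=0}=0
\end{equation}
has a unique solution $\bv$ with
$$\|\pd_t\bv\|_{L_p((0,T),W^1_q)}+\|\bv\|_{L_p((0,T),W^3_q)}+\sup_t\|\bv(t)\|_{W^2_q}
\le C_{p,q}\|\bg\|_{L_p((0,T),W^1_q)}.$$
\end{theorem}

Let $\CB$ be the set of continuous, divergence free, reflection invariant fields $\bu$ on $\BT\times[0,T]$ such that, for every $\tau$, we have $\bu(\cdot,\tau)\in W^2_{m,{\rm loc}}(\dBT)$ and
\begin{equation}\label{B}
\Bigl|\pd_1u_1+B-\frac BD\Bigr|\le\phi(z)\frac BD\quad\text{on }\dBT,\qquad
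[\CZ\nabla\bu]\le K.
\end{equation}
We give $\CB$ the topology of uniform convergence. It is closed and convex. By interpolation, $\nabla\bu$ is continuous on $\dBT\times[0,T]$, and convergence in $\CB$ implies locally uniform convergence of the gradients there. For $0<s\le1$ put
$$\Lambda(s,\tau)=\pd_1u_1((s,0),\tau),\qquad
W(s,\tau)=\int_0^\tau(\Lambda(s,\sigma)+B)\,d\sigma,\qquad\bJ=\diag(1,-1).$$

\begin{lemma}\label{lem:B}
The set $\CB$ is not empty if $K$ exceeds an absolute constant. Every $\bu\in\CB$ satisfies
\begin{gather}
|\pd_2u_1|+|\pd_1u_2|\le CKh_1,\qquad|\nabla\bu|\le1.02\,\frac BD,\qquad
|\bu|\le1.03\,\frac{Br}D,\label{u1}\\
|\nabla\bu-\Lambda(s,\tau)\bJ|+\frac{|\bu-\Lambda(s,\tau)\bJ x|}{r}
\le\frac{CK\alpha B}{D(s,\tau)}\Bigl(\frac rs+\frac sr\Bigr)^{1/2},\label{u2}\\
W(s,\tau)=(1+\vartheta)\int_0^\tau\frac{B\,d\sigma}{D(s,\sigma)},\qquad
|\vartheta(s,\tau)|\le\phi(z(s,\tau)).\label{u3}
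\end{gather}
Here matrices carry the operator norm.
\end{lemma}

\begin{proof}
The functions $\pd_2u_1$ and $\pd_1u_2$ vanish on the axes, so \eqref{morrey} gives the first bound in \eqref{u1}. The second follows from it and from \eqref{B}, since $|1-D|\le1$. Integration along the ray from $0$, where $\bu=0$, gives the third. Summing \eqref{morrey} over the dyadic annuli between $s$ and $r$ bounds the first term in \eqref{u2}, and integration along the ray bounds the second. Since $\phi(z)$ increases with $\tau$, \eqref{u3} follows from \eqref{B}.

To find an element of $\CB$, let
$$\tilde D^n=\ell^n+R^n\chi(\eta\ell/R),\qquad
\Psi=B\chi(r)x_1x_2(\tilde D^{-1}-1),\qquad\bu=(\pd_2\Psi,-\pd_1\Psi).$$
Then $1\le D/\tilde D\le1+\eta$. For $1\le j\le3$, the function $(r\pd_r)^j\tilde D^{-1}$ is bounded by $C\alpha/D$ and vanishes where $\Theta>1+3/\eta$. Also $|\tilde D^{-1}-1|\le C\alpha$ for $r\ge1$. Hence the left side of the first inequality in \eqref{B} is at most $(\eta+C\alpha)B/D$, and $|\nabla^2\bu|\le Ch_2/r$. This gives \eqref{B}.
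\end{proof}

The strain $B/D$ corresponds to the following value of $Q$:
\begin{equation}\label{Qstar}
Q_*=-r\pd_r\Bigl(\frac BD\Bigr)=\frac{\alpha B}R\,\Theta^{-n-1}.
\end{equation}
Thus a stress smaller than the strain by a factor $\alpha$ can sustain the flow.

\begin{proposition}\label{prop}
Suppose that each $\bu\in\CB$ is assigned a reflection invariant symmetric stress $\bS=\bS[\bu]$, continuous on $\dBT\times[0,T]$, with the following properties.
\begin{itemize}
\item[\rm(S1)] $|\bS|\le C\alpha B/D$ and $[\CZ\bS]\le C$ for every $\tau$.
\item[\rm(S2)] $|Q/Q_*-1|\le(4z\phi(z)+\eta)(1-z)^{-3/4}$ wherever $r\le1$ and $\Theta\le Y$.
\item[\rm(S3)] $|\CD\bS|\le C_\alpha R^{-3}$, and $\bu_j\to\bu$ in $\CB$ implies $\bS[\bu_j]\to\bS[\bu]$ pointwise.
\end{itemize}
If $K$ and $Y$ are large enough, then some $\bu\in\CB$ solves \eqref{NS} with $\bS=\bS[\bu]$. For $q=4/(2-\alpha)$, all $T'<T$ and all $p<\infty$ it satisfies, in the variable $t$,
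\begin{equation}\label{reg}
(\nabla\bu,\bS)\in L_\infty((0,T'),W^1_q),\qquad\pd_t\bu\in L_p((0,T),L_q).
\end{equation}
Moreover, $B/(2\ell)\le\|\nabla\bu\|_{L_\infty}\le2B/\ell$ for $t<T$.
\end{proposition}

\begin{proof}
\emph{Step 1: the map.} Given $\bu\in\CB$, let $\bw$ solve \eqref{stokes} with $\bS=\bS[\bu]$. Let $\bv$ solve \eqref{evol} with $\bg=-\pd_t\bw-\bu\cdot\nabla\bu$, and put $\bu^*=\bw+\bv$. Then $\bu^*$ is divergence free and reflection invariant, and
$$\pd_t\bu^*-\Delta\bu^*+\nabla\mathfrak p=\DV\bS-\bu\cdot\nabla\bu.$$
By \eqref{B}, \eqref{u1} and (S1),
$$\bigl\||\bu|(|\nabla\bS|+|\nabla^2\bu|)+|\nabla\bu|^2\bigr\|_{L_m(\Omega_s)}\le C_\alpha s^{8/9-2\alpha}.$$
Sum over dyadic $s$ and use (S3). This bounds $\pd_t\bS$ in $L_m$, and hence $\pd_t\bw$ and $\bg$ in $W^1_m$, by $C_\alpha$ uniformly in time. Theorem \ref{thm:MR} with exponents $(4,m)$ gives
\begin{equation}\label{v}
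\sup_t\|\bv(t)\|_{W^2_m}\le C_\alpha T^{1/4},\qquad
\|\bu^*\|_{W^1_4((0,T),W^1_m)}\le C_\alpha.
\end{equation}

\emph{Step 2: $\bu^*\in\CB$.} Since $r^{1/9}/h_i\le C_\alpha$, Lemma \ref{lem:stokes} and \eqref{v} give $[\CZ\nabla\bu^*]\le C+C_\alpha T^{1/4}$. This is at most $K$ if $K\ge C+1$.

The weights $\cos4\theta$ and $\sin4\theta$ have mean zero, so $|Q|\le Ch_1$ by \eqref{morrey}. Note that $\kappa_1\ge7/4$ and $\Theta^n=(1-z^n)^{-1}\le(1-z)^{-1}$. For $\Theta>Y$ we therefore have
$$|Q/Q_*-1|\le C\Theta^{n-3/4}\le C\Theta^{5n/8}\le CY^{-1/8}(1-z)^{-3/4}.$$
We fix $Y$ with $CY^{-1/8}\le\eta$. Then the inequality in (S2) holds for all $r\le1$.

At fixed $\tau>0$, \eqref{Qstar} reads $Q_*\,ds/s=-(B/\ell)\,dz$. Since $\phi'=8(1-z)^{-3/4}\phi$, we obtain for $r\le1$
\begin{align*}
\Bigl|\int_r^1(Q-Q_*)\frac{ds}s\Bigr|
&\le\frac B\ell\int_0^z(4\zeta\phi(\zeta)+\eta)(1-\zeta)^{-3/4}\,d\zeta\\
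&\le\frac{Bz}\ell\Bigl(\frac{\phi(z)}2+4\eta\Bigr)\le\frac34\phi(z)\frac BD.
\end{align*}
Furthermore $\int_r^1Q_*\,ds/s=B/D-B/D(1,\tau)$, and $|D-1|\le C\alpha$ for $r\ge1$. Hence \eqref{key} and \eqref{v} give, for all $x\ne0$,
$$\Bigl|\pd_1u_1^*+B-\frac BD\Bigr|\le\Bigl(\frac34\phi(z)+C\alpha+C_\alpha T^{1/4}\Bigr)\frac BD
\le\phi(z)\frac BD.$$
The case $\tau=0$ follows by continuity. Thus $\bu^*\in\CB$.

\emph{Step 3: the fixed point.} By \eqref{v} and $m>2$, the image of $\CB$ is relatively compact. Let $\bu_j\to\bu$ in $\CB$. By (S1), (S3) and dominated convergence, $\bS[\bu_j]\to\bS[\bu]$ in $L_2(\BT\times(0,T))$. Therefore $\bw_j\to\bw$ and $\bg_j\to\bg$ as distributions. The $\bg_j$ are bounded in $L_4((0,T),W^1_m)$, so $\bv_j\to\bv$ weakly. By compactness, $\bu_j^*\to\bu^*$ uniformly. Schauder's theorem now gives a fixed point, which solves \eqref{NS}.

\emph{Step 4: regularity.} For $t<T$, H\"older's inequality yields
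\begin{equation}\label{Lq}
\|\nabla\varphi\|_{L_q(\Omega_s)}\le Cs^{2/q-1}h_1(s,\tau)[\CZ\varphi]
\le C_\alpha\ell^{-7/4}s^{\alpha/4}[\CZ\varphi].
\end{equation}
This is summable over dyadic $s$. Apply it to the bounded functions $\nabla\bu$ and $\bS$, for which the origin is removable. We get the first part of \eqref{reg}, with a bound at every $t\in[0,T']$. The second part follows from Step 1 and Theorem \ref{thm:MR}. The last assertion follows from \eqref{u1} and from \eqref{B} as $r\to0$.
\end{proof}

\section{The Oldroyd-B stress along characteristic curves}\label{sec:OB}

Here $B=100$ and $D=R+\tau$. Fix $\bu\in\CB$ and write $\lambda=\pd_1u_1$. By \eqref{B} and \eqref{u1},
\begin{equation}\label{rates}
\Bigl|\lambda+100-\frac{100}D\Bigr|\le\frac1D,\qquad|\CD\log r|\le\frac{103}D,\qquad
|\CD D-1|\le103\alpha.
\end{equation}
Consequently $R^2/D$ decreases and $RD$ increases with $\tau$ along characteristic curves. A curve through a point of $\dBT$ thus stays away from the origin on the whole interval $0\le\tau\le T$. The flow consists of area preserving $C^1$ diffeomorphisms of $\dBT$, up to and including the blow-up time.

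We first choose the angular shape of the final stress. The density argument below is that of Wiener's theorem on translates.

\begin{lemma}\label{lem:P}
There is a smooth function $P\ge1$ on $\BR^2\setminus\{0\}$, homogeneous of degree $0$ and even in each variable, such that
$$f(W)=\frac{e^{-2W}}{4\pi}\int_0^{2\pi}P(e^W\cos\theta,e^{-W}\sin\theta)\cos4\theta\,d\theta$$
satisfies $|f(W)-100e^{-W/50}|\le\eta e^{-W/60}$ for all $W\ge0$.
\end{lemma}

\begin{proof}
Take $P=P_0(\log|x_2/x_1|)$ with $P_0'=g$ smooth and compactly supported. Adding a constant ensures $P\ge1$ and does not change $f$. Integration by parts in the variable $y=\log\tan\theta$ gives
$$e^{2W}f(W)=\frac1{2\pi}\int_\BR\frac{\sinh y}{\cosh^2y}\,g(y-2W)\,dy.$$
The Fourier transform of $\sinh y/\cosh^2y$ is a nonzero multiple of $\xi/\cosh(\pi\xi/2)$. If a finite measure annihilates all these functions of $W$, its Fourier transform therefore vanishes off $0$, and so the measure is zero. By the Hahn-Banach theorem, they are uniformly dense in the continuous functions vanishing at infinity.

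Choose $W_0$ with $100e^{-W_0/300}\le\eta/2$, and a continuous compactly supported $\zeta:\BR\to[0,1]$ equal to $1$ on $[0,W_0]$. It suffices to approximate $100\zeta(W)e^{2W-W/50}$ within $\eta/2$.
\end{proof}

For continuous functions on $\dBT\times[0,T]$ which lie in $W^1_{m,{\rm loc}}(\dBT)$ at each time, set
\begin{gather*}
|\varphi|_\tau=\alpha^{-1}\sup_xD|\varphi|+[\CZ\varphi],\qquad\|\varphi\|=\sup_\tau|\varphi|_\tau,\\
\|g\|'=\sup_\tau\bigl(\alpha^{-1}\sup_xD^2|g|+[D\,\CZ g]\bigr).
\end{gather*}
The next lemma explains the different weights for $\pd_1$ and $\pd_2$. It also determines from which end each stress component must be integrated.

\begin{lemma}\label{lem:tr}
Let $j\in\{-2,0,2\}$ and $k'\in\{0,k\}$. Put $\tau_0=0$ if $j=-2$, and $\tau_0=T$ otherwise. The solution of $\CD\varphi=(j\lambda+k')\varphi+g$ with data prescribed at $\tau=\tau_0$ satisfies
$$\|\varphi\|\le C(|\varphi|_{\tau_0}+\|g\|').$$
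\end{lemma}

\begin{proof}
Upper signs refer to $j=-2$ and lower signs to $j=0,2$. By \eqref{rates}, $V=D|\varphi|/\alpha$ satisfies
$$\pm\CD V\le\Bigl(-\frac1{2D}+C\Bigr)V+\frac{\|g\|'}D.$$
Comparison along characteristic curves gives $V\le C(|\varphi|_{\tau_0}+\|g\|')$.

By Duhamel's formula, $\varphi$ is locally in $W^1_m$, and along almost every curve
\begin{align*}
\CD\pd_1\varphi&=((j+1)\lambda+k')\pd_1\varphi+\pd_1u_2\,\pd_2\varphi+j\varphi\,\pd_1\lambda+\pd_1g,\\
\CD\pd_2\varphi&=((j-1)\lambda+k')\pd_2\varphi+\pd_2u_1\,\pd_1\varphi+j\varphi\,\pd_2\lambda+\pd_2g.
\end{align*}
Also $\CD\log h_i^{-1}=(\kappa_i+O(\alpha))/D$. The principal growth rates of the two terms of $Z=\CZ\varphi$ are therefore $D^{-1}$ times
$$\bigl(100(j+1)+75,\ 100(j-1)+125\bigr)=
\begin{cases}(-25,-175)&(j=-2),\\(175,25)&(j=0),\\(375,225)&(j=2).\end{cases}$$
Apart from bounded terms, the error in $\lambda$ changes these rates by at most $3/D$, and the factor $r^{1/9}$ by at most $103/(9D)$. By \eqref{u1}, the coefficients coupling the two terms are at most
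$$CKh_1^2/h_2=CK\alpha BR^{-1}\Theta^{-25}=O(\alpha/D).$$
Since $3+103/9<15$, we obtain
$$\pm\CD Z\le\Bigl(-\frac{10}D+C\Bigr)Z+\frac GD,\qquad G=D\,\CZ g+2\alpha V\CZ\lambda.$$
Here $[G]\le C(|\varphi|_{\tau_0}+\|g\|')$, because $\alpha K\le1$.

Fix $s\in(0,1]$ and let $\omega=(r/s+s/r)^{-1/100}D^{\pm1/m}$. Then $|\CD\log\omega|\le2/D$, and Young's inequality gives
$$\pm\CD(\omega Z)^m\le C(\omega Z)^m+D^{-1}(\omega G)^m.$$
Integrate along the curves and then over $\BT$, using the preservation of area. Summing over dyadic annuli with \eqref{slow}, we find
\begin{multline*}
D(s,\tau)^{\pm1}\|Z(\tau)\|^m_{L_m(\Omega_s)}\\
\le C\Bigl(D(s,\tau_0)^{\pm1}+\Bigl|\int_{\tau_0}^\tau D(s,\sigma)^{\pm1-1}d\sigma\Bigr|\Bigr)
(|\varphi|_{\tau_0}+\|g\|')^m.
\end{multline*}
For either sign, the first parenthesis on the right equals $D(s,\tau)^{\pm1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
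\emph{Step 1: construction of $\bS[\bu]$.} Let $(\bar\rho,\epsilon)=(\rho_*,0)$ in case (1) and $(\bar\rho,\epsilon)=(0,\alpha)$ in case (2). Write
$$\rho=\bar\rho+\varrho,\qquad\bS=\mu\bI+\begin{pmatrix}a&c\\c&d\end{pmatrix},\qquad
\mu=\bar\rho(1-e^{-kt})\le CT.$$
Then \eqref{OB} becomes $\CD\varrho=0$ and
\begin{equation}\label{acd}\begin{split}
\CD a-(k-2\lambda)a&=-2c\,\pd_2u_1-k\varrho-2\mu\lambda,\\
\CD c-kc&=-a\,\pd_1u_2-d\,\pd_2u_1-\mu(\pd_1u_2+\pd_2u_1),\\
\CD d-(k+2\lambda)d&=-2c\,\pd_1u_2-k\varrho+2\mu\lambda.
\end{split}\end{equation}
We prescribe $a$ at the blow-up time and the other unknowns at the initial time:
\begin{equation}\label{data}\begin{split}
&a=a_T:=\alpha\bigl(\chi(r)R^{-1}P+1-\chi(r)\bigr)\quad\text{at }\tau=0,\\
&c=0,\quad d=\varrho=\epsilon a\quad\text{at }\tau=T.
\end{split}\end{equation}

Given $(a,c,d)$, define $\varrho$ by $\CD\varrho=0$ and \eqref{data}. Lemma \ref{lem:tr} gives $\|\varrho\|\le C\alpha\|a\|$. Insert these functions in the right sides of \eqref{acd} and \eqref{data}, and solve the three scalar equations. This defines an affine map of $(a,c,d)$. By \eqref{B} and \eqref{u1},
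$$\|\varphi\,\pd_2u_1\|'+\|\varphi\,\pd_1u_2\|'\le CK\alpha\|\varphi\|,\q\|\varrho\|'\le2\|\varrho\|,\quad
\|\mu\nabla\bu\|'\le C_\alpha T\le\alpha.$$
Also $|a_T|_0\le C$. By Lemma \ref{lem:tr}, the map is a contraction with constant $CK\alpha$. Its fixed point is reflection invariant and satisfies
\begin{equation}\label{est}
\|a\|\le C,\qquad\|c\|+\|d\|+\|\varrho\|\le CK\alpha.
\end{equation}
This gives (S1) and, with \eqref{acd}, the bound in (S3). If $\bu_j\to\bu$ in $\CB$, the flows and velocity gradients converge locally uniformly on $\dBT\times[0,T]$. Hence so does each Picard iterate starting from zero. The contraction is uniform on $\CB$, so (S3) follows.

\emph{Step 2: proof of} (S2). Let $|x|=s\le1$ and $\Theta(s,\tau)\le Y$, and write $R=s^\alpha$. Let $X(\sigma)$ be the characteristic curve with $X(\tau)=x$. The monotonicity of $R^2/D$ gives $|X(\sigma)|^\alpha\ge R/Y$ for $0\le\sigma\le\tau$. Since $\tau\le YR$, \eqref{rates} then gives $|\log(|X|/s)|\le103Y^2$. Also $|X|\le2$, as $\bu$ is bounded and $T$ is small. By \eqref{u2}, \eqref{acd} and \eqref{est}, along this curve
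\begin{align*}
X'&=-(\Lambda(s,\sigma)+B)\bJ X+s\,O(\alpha R^{-1}+1),\\
a'&=-2(\Lambda(s,\sigma)+B)a+\alpha R^{-1}O(\alpha R^{-1}+1).
\end{align*}
Now $\tau(\alpha R^{-1}+1)=O(\alpha)$, and \eqref{u3} reads $W=100(1+\vartheta)\log\Theta$. Hence
$$X(0)=(e^Wx_1,e^{-W}x_2)+O(\alpha s),\qquad|X(0)|^{-\alpha}=R^{-1}(1+O(\alpha)),$$
and therefore
\begin{equation}\label{a}
a(x,\tau)=\frac\alpha R\Bigl(e^{-2W}P(e^Wx_1,e^{-W}x_2)+O(\alpha)\Bigr).
\end{equation}
Since $c,d=O(\alpha^2/R)$, it follows that $Q/Q_*=\Theta^2f(W)/100+O(\alpha)$. By Lemma \ref{lem:P} and $W\ge99\log\Theta$,
$$|Q/Q_*-1|\le|\Theta^{-2\vartheta}-1|+\frac\eta{100}\Theta^{1/2}+O(\alpha).$$
Here $\Theta=(1-z)^{-1}$ and $\log\Theta\le(\Theta-1)\Theta^{-1/2}=z\Theta^{1/2}$. Thus
$$|\Theta^{-2\vartheta}-1|\le2\phi(z)\Theta^{1/50}\log\Theta\le2z\phi(z)(1-z)^{-3/4},$$
which proves (S2).

\emph{Step 3: conclusion.} Proposition \ref{prop} gives a solution of \eqref{NS}, \eqref{OB}. It is strong by \eqref{reg}, by \eqref{Lq} for $\varrho$, and by the equations. The bounds for $\nabla\bu$ and the upper bound for $\bS$ have been proved. Taking $R=\tau$ in \eqref{a} gives $\|\bS\|_{L_\infty}\ge2^{-203}\alpha/\tau$. In case (1) we have $\varrho=0$, and the proof is complete.

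In case (2), let $a_0=a|_{t=0}$. Then $\rho_0=\alpha a_0$ and $\bS_0=\rho_0\,\diag(\alpha^{-1},1)$. By \eqref{lodge}, along every characteristic curve $\bS$ is $a_0$ times a positive definite matrix. Since $a_T>0$, we get $a_0>0$ on $\dBT$, and so $a_0(0)\ge0$. Suppose $a_0(0)>0$. At the origin $\bu=0$ and $c=0$, so there
$$\pd_ta\ge\bigl(198(T-t)^{-1}-200-k\bigr)a>-\infty,\qquad a>0.$$
This contradicts $a\le C(T-t)^{-1}$. Hence $\rho_0(0)=0$.
\end{proof}

\section{The FENE-P stress along characteristic curves}

We now use the second line of \eqref{par}. Then $\alpha^2B$ is a positive constant independent of $\alpha$, and
\begin{equation}\label{clock}
\frac BD=\frac32\alpha\,\pd_\tau D,\qquad\int_0^\tau\frac BD\,d\sigma=\frac32\alpha(D-R),\qquad
B\tau=\frac34\alpha\ell^2\le\alpha^2D.
\end{equation}
The total deformation will be small, so all components can be integrated from the blow-up time.

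\begin{proof}[Proof of Theorem \ref{main2}]
\emph{Step 1: construction of $\bS[\bu]$.} Let $\bu\in\CB$. By \eqref{u1} and \eqref{clock}, $\int_0^T\|\nabla\bu\|_{L_\infty}d\tau\le2\alpha^2$. The area preserving flow $X(\xi,\tau)$ with $X(\xi,0)=\xi$ therefore satisfies
\begin{equation}\label{X}
|X-\xi|\le C\alpha^2|\xi|,\qquad|\nabla_\xi X-\bI|\le C\alpha^2.
\end{equation}
Put $\bA_*=\frac b3\diag(2,1)$. We solve \eqref{FP} along this flow, starting at $\tau=0$ from
$$\bA=(1-\psi_T)\bA_*,\qquad
\psi_T=\alpha\bigl(\chi(r)R(1+\delta\cos2\theta)+1-\chi(r)\bigr).$$

Consider the curve through $(x,\tau)$, $x\ne0$, and evaluate $R,D,\Lambda,\vartheta$ at the radius $s=\min(|x|,1)$. As long as $\psi\ge\alpha D/4$ and $|\bA-\bA_*|\le1$, we have $\psi^{-1}\le C\alpha B/D$ and $|\CD\bA|\le CB/D$. By \eqref{clock},
\begin{equation}\label{A}
|\bA-\bA_*|\le C\alpha.
\end{equation}
Taking the trace in \eqref{FP} and using \eqref{u2}, we get
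$$\CD\psi=\frac2b\tr\bigl((\nabla\bu)\bA\bigr)-\frac kb(\psi^{-1}\tr\bA-2)
=\frac23\Lambda+O\Bigl(\frac{\alpha B}D\Bigr).$$
By \eqref{u3}, \eqref{clock} and \eqref{X}, integration gives
\begin{equation}\label{psi}
\psi=\psi_T(x)+\alpha(1+\vartheta)(D-R)+O(\alpha^2D).
\end{equation}
Since $\alpha R/2\le\psi_T\le2\alpha R$, this implies
\begin{equation}\label{psi2}
\alpha D/3\le\psi\le3\alpha D.
\end{equation}
Both provisional bounds are improved. Hence the solution exists for $0\le\tau\le T$ and satisfies \eqref{A}--\eqref{psi2}. For $\bS=\rho_*\psi^{-1}\bA$ we obtain $|\bS|\le C\alpha B/D$ and $|\CD\bS|\le C_\alpha D^{-3}$. Continuous dependence for ordinary differential equations completes the proof of (S3).

\emph{Step 2: proof of} (S1). Fix $s\in(0,1]$ and set
$$N(\tau)=s^{1/9}\|\nabla_\xi(\bA(X(\xi,\tau),\tau))\|_{L_m(\Omega_s)}.$$
Then $N(0)\le C\alpha R$. The derivative of the right side of \eqref{FP} with respect to $\bA$ is bounded by $C(|\nabla\bu|+\psi^{-2})\le CB/D^2$. Differentiating in $\xi$ and using \eqref{B} and \eqref{X}, we find
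$$\frac{dN}{d\tau}\le\frac{CB}{D^2}N+CKh_1.$$
By \eqref{clock}, in the variable $\Theta=D/R$ this reads
$$\frac{dN}{d\Theta}\le\frac{C\alpha}\Theta N+CK\alpha^2R\,\Theta^{-3/4}.$$
Since $C\alpha\le1/8$ and $K\alpha\le1$, we get $N\le C\alpha R\,\Theta^{1/4}$. Moreover $|\nabla\bS|\le C\psi^{-2}|\nabla\bA|\le CBD^{-2}|\nabla\bA|$. Returning to the variable $x$ by \eqref{X}, we conclude that
$$s^{1/9}\|\nabla\bS\|_{L_m(\Omega_s)}\le C\alpha BR^{-1}\Theta^{-7/4}=Ch_1(s,\tau).$$
This completes the proof of (S1).

\emph{Step 3: proof of} (S2). Let $r\le1$ and $\Theta\le Y$. Put $H=\Theta+\vartheta(\Theta-1)\ge1$, which is independent of $\theta$. By \eqref{psi}, $\psi=\alpha R(H+\delta\cos2\theta+O(\alpha))$. With \eqref{A} this gives
$$Q=\frac{\rho_*b}{12\pi\alpha R}\Bigl(\int_0^{2\pi}\frac{\cos4\theta\,d\theta}{H+\delta\cos2\theta}+O(\alpha)\Bigr).$$
Expand the integrand in powers of $\delta/H$. The first two terms integrate to zero, and the integral equals $\frac\pi2\delta^2H^{-3}(1+\beta)$ with $|\beta|\le6\delta$. By the choice of $B$,
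$$Q/Q_*=(\Theta/H)^3(1+\beta)+O(\alpha).$$
Since $1-\Theta^{-1}\le1-\Theta^{-2}=z^2$, we have $|H/\Theta-1|\le z\phi(z)\le1/100$. Therefore
$$|Q/Q_*-1|\le4z\phi(z)+7\delta+O(\alpha)\le4z\phi(z)+\eta,$$
which is (S2).

\emph{Step 4: conclusion.} Proposition \ref{prop} gives a solution of \eqref{NS}, \eqref{FP}. It is strong by \eqref{reg}, \eqref{psi2} and the identity $\bA=(\rho_*+b^{-1}\tr\bS)^{-1}\bS$. The bound $\bA\ge\frac b4\bI$ follows from \eqref{A}. By \eqref{psi2} and continuity,
$$\alpha\ell/3\le\min_x\psi\le\psi|_{x=0}\le3\alpha\ell.$$
Since $\ell$ is a constant multiple of $\sqrt{T-t}$, this gives the rate for $\bS$ and the limit $\tr\bA(0,t)\to b$. The rate for $\nabla\bu$ is contained in Proposition \ref{prop}.
\end{proof}

\end{document}
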